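\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\om}{\omega}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title[Critical ensembles with fixed energy]
{Scaling limits for critical random-cluster and Ising ensembles with fixed energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when fixing the number of open edges changes the macroscopic
geometry of the critical planar random-cluster model. It does not for
$1<q\le2$, and it does for $2<q\le4$. This is the dichotomy predicted by
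Fisher renormalization. In the marginal case we also show that the interfaces
of a uniformly random Ising configuration of prescribed critical energy
converge to $\mathrm{CLE}_3$.
\end{abstract}
\maketitle

\section{Introduction and statement of the result}

Let $1<q\le4$, and let $E$ be a finite set of edges of the square lattice,
depending on a large integer $L$. We consider two geometries. In the first,
$E$ consists of all $2L^2$ edges of the torus $(\Z/L\Z)^2$. In the second,
$\Omega$ is a bounded Jordan domain with Lipschitz boundary, and $E$ consists
of the edges inside a simple lattice polygon which follows $L\,\partial\Omega$
at bounded distance. The other edges of $\Z^2$ are then \emph{frozen}. They
are all closed (free boundary condition), or all open (wired), or open on one
side and closed on the other side of two curves which leave two marked points
of the boundary non-tangentially (Dobrushin).

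For $\om\in\{0,1\}^E$ let $H(\om)=\sum_{e\in E}\om_e$, and let $k(\om)$ be the
number of open clusters. In a domain we include the frozen edges and count the
clusters meeting a fixed large box. The critical \emph{random-cluster measure}
is
\[
\PP(\om)\ \propto\ \Bigl(\frac p{1-p}\Bigr)^{H(\om)}q^{k(\om)},\qquad
p=\frac{\sqrt q}{1+\sqrt q}.
\]
We treat the critical \emph{Ising measure} alongside it, on the torus or in a
domain with plus boundary spins, and regard it as a case with $q=2$. There $H$
is half the number of edges joining opposite spins, which is an integer.

The Ising interfaces with plus boundary condition converge to nested
$\mathrm{CLE}_3$ \cite{BH}. The random-cluster interface with Dobrushin
boundary condition converges to $\mathrm{SLE}_\kappa$, where
$\kappa=4\pi/\arccos(-\sqrt q/2)$; see \cite{CDHKS} for $q=2$ and \cite{OAI}
for general $q$. We study the constrained measures
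\[
\PP^m=\PP(\,\cdot\mid H=m).
\]
For the random-cluster model, $\PP^m$ gives weight $q^{k(\om)}$ to the
subgraphs with exactly $m$ edges, and is called the \emph{canonical ensemble}.
For the Ising model it is the uniform distribution on an energy level, the
\emph{microcanonical ensemble}. The question is whether $\PP^m$ and $\PP$ have
the same scaling limit.

Write $\La_r(x)=x+[-r,r]^2$ and $\La_r=\La_r(0)$. The \emph{mixing rate}
$\De(r)$ of \cite{DM} is the difference between the probabilities that an edge
at the origin is open under wired and under free boundary conditions on
$\La_r$. It satisfies $\De(r)=r^{-\iota+o(1)}$ with $\iota=3\kappa/8-1$
\cite{CDH,P}. Thus $\iota\ge1/2$, and $\iota-1$ has the sign of $2-q$. Put
\begin{equation}\label{b}
\Gamma(r)=\sum_{j\le r}j\De(j)^2,\qquad
b(r)=r\sqrt{\Gamma(r)}\asymp
\begin{cases}r,&q<2,\\ r\sqrt{\log 2r},&q=2,\\ r^2\De(r),&q>2.\end{cases}
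\end{equation}
The number $b(L)$ will turn out to be the size of the fluctuations of $H$.

Let $s$ be a power of two. The grid of mesh $s$ cuts the lattice into
\emph{cells}; on the torus the last row and column may be narrower. An edge
belongs to the half-open square that contains its lower left endpoint. To
each cell $Q$ we attach its \emph{data} $\Pi_Q$.
\begin{itemize}
\item In the random-cluster model, call a vertex a \emph{terminal} of $Q$ if it
is incident to edges both in and outside $Q$. Then $\Pi_Q$ records which
terminals are connected by open paths within $Q$.
\item In the Ising model, $\Pi_Q$ records the spins on the boundary of the
square and the way in which the interfaces crossing the square pair up their
endpoints. At a face with alternating spins the interfaces separate the two
plus spins.
\end{itemize}
Let $\G_s$ be the $\sigma$-algebra generated by all the $\Pi_Q$. It decreases
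as $s$ grows, and it determines every interface up to an error $O(s)$.

Finally, fix a small $\varepsilon>0$ and two boxes $B_1,B_2$ of radius
$\varepsilon L$ at fixed macroscopic positions, such that the concentric boxes
of double radius are disjoint and contain no frozen edge. For $K\ge1$ put
$r=\lfloor\varepsilon L/(10K)\rfloor$ and place a square array of $K^2$
disjoint boxes $\La_{5r}(x_j)$ in $B_2$. Let $A_K$ be the event that each
annulus $\La_{4r}(x_j)\setminus\La_{2r}(x_j)$ contains an open circuit around
its centre. For fixed $K$ this is a macroscopic crossing event.

\begin{theorem}
Fix $M>0$, and let $m$ range over the integers with $|m-\EE H|\le Mb(L)$.

{\rm(a)} Let $\PP$ be the random-cluster measure with $1<q\le2$, or the Ising
measure. Let $s=s(L)\le L$ be powers of two with $s\to\infty$, and for $q=2$
assume that $\log s/\log L\to1$. Then, uniformly in $m$,
\[
\sup_{A\in\G_s}|\PP^m(A)-\PP(A)|\longrightarrow0\qquad(L\to\infty).
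\]

{\rm(b)} Let $2<q\le4$. There are constants $c>0$ and $C=C(M)$ such that, for
every $K$, all sufficiently large $L$ and all such $m$,
\[
\PP(A_K)\ge c^{K^2},\qquad \PP^m(A_K)\le CK^{-1/3}\,\PP(A_K).
\]
In particular, for a large fixed $K$ the difference $\PP(A_K)-\PP^m(A_K)$
stays bounded away from zero.
\end{theorem}

\begin{corollary}\label{conf}
Let $m$ be as above. For $1<q\le2$ the wrapping probabilities on the torus
under $\PP^m$ and $\PP$ differ by $o(1)$, and the Dobrushin interface under
$\PP^m$ converges to $\mathrm{SLE}_\kappa$. The interfaces of the
microcanonical Ising model with plus boundary condition converge to nested
$\mathrm{CLE}_3$.
\end{corollary}

On the torus we have $|\EE H-L^2|\lesssim L^2\De(L)\lesssim b(L)$ for the
random-cluster model. The theorem therefore covers the self-dual value $m=L^2$
for every $q\in(1,4]$.

The problem goes back to Fisher \cite{F}, who argued that a constraint on an
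energy-like quantity modifies critical behaviour when the specific heat
exponent $\alpha$ is positive. Finite-size versions were developed
non-rigorously by Bruce and Wilding \cite{BW} for the microcanonical ensemble
and by Deng and Bl\"ote \cite{DB} for the canonical one. The closest earlier
work is that of Hu and Deng \cite{HD}; see also \cite{HBD} for $q=1$. On the
basis of scaling arguments and simulations they predict that fixing the number
of edges leaves critical wrapping probabilities and similar quantities
unchanged if $\alpha\le0$, and gives them new universal values if $\alpha>0$.
Here $\alpha>0$ means $\iota<1$, that is, $q>2$. Our theorem proves the
prediction for wrapping probabilities when $\alpha\le0$, and proves that the
scaling limit changes when $\alpha>0$. In the latter case we do not identify
the new limit, and the events that distinguish the two ensembles are the
$A_K$, not the wrapping events.

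The rigorous results on equivalence of ensembles known to us concern local
observables or non-critical regimes; see \cite{DT,DSZ,CO}. For the total
energy of the critical Ising model, central limit theorems were obtained from
the exact partition function in \cite{DC,J}. They do not address a single
energy level or the geometry on it. For $q=2$ our proof uses only results
which predate the recent work on general $q$. For $q\ne2$ it uses the value
of $\iota$, taken from the preprints \cite{CDH} ($q=4$) and \cite{P} ($q<4$).
The latter builds on \cite{OAI} and on an estimate of Liu, Wu and Zhuang.

The proof passes from $\PP$ to $\PP^m$ by Fourier inversion in the constrained
quantity, with the observable kept inside the transform. This method was used
for Gibbs fields by Dobrushin and Tirozzi \cite{DT}, from whom we also take the
use of conditional independence to bound the transform, and for fixed trace
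random matrices by G\"otze and Gordin \cite{GG}. At criticality one has to
work at all scales at once, and to find out how much of the variance of $H$
is carried by large-scale connections. Section 2 gives the inversion formula
and an outline. Section 3 contains the estimates and the proof of the theorem.

\section{Cells, an inversion formula and an outline of the proof}

Write $H=\sum_eh_e$. Here $h_e=\om_e$ in the random-cluster model, while in
the Ising model $h_e$ is $1/2$ if $e$ joins opposite spins and $0$ otherwise.
For a set $S$ of edges let $H_S=\sum_{e\in S}h_e$. Denote by $\phi$ the
critical measure of the same model in the whole plane. For a cell $Q$ put
\[
\psi_Q(t)=\EE\bigl[e^{itH_Q}\mid\Pi_Q\bigr],\qquad V_Q=\Var(H_Q\mid\Pi_Q).
\]

\begin{lemma}\label{inv}
Condition on the data of some family of cells and on the configuration outside
these cells. Then the configurations in these cells are independent. For a
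full square cell without frozen edges, the conditional law depends only on
$\Pi_Q$ and is the same under $\PP$ and under $\phi$. In particular,
\begin{equation}\label{fourier}
\PP(H=m\mid\G_s)=\frac1{2\pi}\int_{-\pi}^{\pi}e^{-itm}\prod_Q\psi_Q(t)\,dt .
\end{equation}
The density of $\PP^m$ with respect to $\PP$ on $\G_s$ equals
$\PP(H=m\mid\G_s)/\PP(H=m)$.
\end{lemma}

\begin{proof}
Let $k_Q(\om)$ count the clusters within $Q$ that contain no terminal. Then
$k(\om)-\sum k_Q(\om)$, summed over the chosen cells, is a function of the
conditioning. So the conditional weight is a product over these cells. For the
Ising model use the Markov property. The last two statements are Fourier
inversion and Bayes' formula.
\end{proof}

Suppose that $q\le2$. A function of $\Pi_Q$ has covariance of order at most
$\De(s)$ with a central edge of $Q$, and $s^2\De(s)=o(b(s))$. This will imply
that $\Pi_Q$ explains a vanishing part of the variance of $H_Q$. Moreover,
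$\Gamma$ varies slowly, so that almost all the variance of $H$ arises within
cells. The product in \eqref{fourier} is then close to a non-random Gaussian
function, and the density in Lemma \ref{inv} is close to one.

For $q>2$ the two quantities $s^2\De(s)$ and $b(s)$ are comparable. On the
event $A_K$ the variable $H$ is shifted upwards by many multiples of $b(L)$.
Decay of the Fourier transform turns this into a bound for the probability of
a single value of $H$.

We record here why part (a) implies Corollary \ref{conf}. Take $s$ of order
$L/\log L$, and couple $\PP^m$ and $\PP$ so that all data agree with
probability $1-o(1)$. Two configurations with the same data have the same
wrapping events, since a cycle can be cut at terminals and rerouted within
cells. In both models the data determine how the interfaces entering a cell
are paired; for the random-cluster model this follows from planarity. Hence
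every interface which leaves a cell has a partner passing through the same
points of the cell boundaries in the same order. The two are at uniform
distance $O(s)$ after reparametrization, and all other loops have diameter
$O(s)$. It remains to apply \cite{BH,CDHKS,OAI}.

\section{Proofs}

Constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on
$q$ and the geometry unless stated otherwise. Radii are rounded to integers.
The box $\La_r(e)$ is centred at the lower left endpoint of $e$, and $|e-f|$
is the sup-distance between such endpoints. We freely use the FKG inequality,
the domain Markov property, comparison of boundary conditions, duality and the
Edwards--Sokal coupling \cite{Gr}. We also need the following known facts.

\smallskip\noindent
(F1) \cite{DST} For $R\ge2r$ and any boundary condition, the annulus
$\La_R\setminus\La_r$ contains an open circuit around $\La_r$ with probability
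at least $\max\{c,1-C(r/R)^c\}$. The same holds for dual circuits.

\smallskip\noindent
(F2) \cite{DST,DM} For $R\ge2r$ and any boundary condition on $\La_R$, the law
of the configuration in $\La_r$ has a density $g$ with respect to $\phi$ such
that $|\log g|\le C(r/R)^c$.

\smallskip\noindent
(F3) The function $\De$ decreases, and for every $\delta>0$ and $r\le R$,
\[
C_\delta^{-1}(r/R)^{\iota+\delta}\le\De(R)/\De(r)\le C_\delta(r/R)^{\iota-\delta}.
\]
This follows from \cite[Theorem 1.6(ii)]{DM} together with
\cite[Theorem 1.1]{P} for $q<4$ and the scale-to-scale estimates of \cite{CDH}
for $q=4$. For $q=2$ one has $\De(r)\asymp1/r$ \cite{HS}. These bounds give
\eqref{b}.

\smallskip\noindent
(F4) Let $\pi_4(r,R)$ be the $\phi$-probability that two distinct clusters of
$\La_R\setminus\La_r$ cross this annulus. For $q\le2$,
\[
\pi_4(r,R)\lesssim(r/R)^c\,\De(R)/\De(r).
\]
This is \cite[Theorem 1.6(ii),(iv)]{DM} combined with the
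quasi-multiplicativity of arm events \cite[Section 6]{DMT}.

\smallskip\noindent
(F5) \cite[Section 1.4]{DM} Let $u(\theta)$ be the edge density and
$\ell(\theta)$ the characteristic length of the plane model in which $p/(1-p)$
is multiplied by $e^\theta$. Then $u$ is continuous, $u(0)=1/2$, and for
$0<|\theta|\le1$
\[
\ell(\theta)^2\De(\ell(\theta))\asymp|\theta|^{-1},\qquad
u'(\theta)\lesssim\Gamma(\ell(\theta)).
\]
The second relation is the estimate of the specific heat in that paper.

\smallskip\noindent
(F6) For $q=2$ and $e\ne f$, one has
$\Cov_\phi(\om_e,\om_f)\asymp(1+|e-f|)^{-2}$ \cite{He,DM}. In the plane Ising
model, four interface arcs cross $\La_R\setminus\La_r$ with probability
$O((r/R)^2)$. Indeed, they give four alternating spin arms, those of one sign
being allowed diagonal steps, and this event has probability
$(r/R)^{21/8+o(1)}$; see \cite[Theorem 1.1 and Sections 2--3]{KL} and \cite{W}.

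\smallskip
By duality and monotonicity in the domain, the wired edge density at the centre
of $\La_r$ exceeds $1/2$ by at least $\De(r+2)/2$, and the free one falls short
of $1/2$ by at least as much. Suppose that $\La_{4r}\setminus\La_{2r}$ contains
an open circuit. Condition on the outermost one and on everything outside it.
Comparison with the wired measure on $\La_{5r}(e)$ gives
\begin{equation}\label{shift}
\EE[H_{\La_r}\mid\text{circuit}]\ge\tfrac12|\La_r|+c\,r^2\De(r),
\end{equation}
where $|\La_r|$ counts edges. A dual circuit gives a shift of the same size in
the opposite direction.

Let $d_e$ be the largest $r$ such that $\La_r(e)$ contains no frozen edge. Let
$\rho_e\ge d_e$ be the largest $r$ such that the frozen edges in $\La_r(e)$ all
have the same state. Both are rounded up to $1$ when necessary; bounds by
$\De(d_e)$ are then trivial up to a constant. On the torus set
$d_e=\rho_e=L/4$, and in the plane $d_e=\rho_e=\infty$. In a domain the
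Lipschitz assumption has three consequences.
\begin{itemize}
\item A box of radius $R$ contains $O(Rd)$ edges with $d_e\le d$.
\item The edges with $d_e\le R$ are covered by $O(L/R)$ such boxes, for
$R\lesssim L$.
\item Under Dobrushin conditions, $e$ is within distance $O(\rho_e)$ of a
marked point. Under free or wired conditions, $\rho_e=\infty$.
\end{itemize}

We start with moments in the random-cluster model.

\begin{lemma}\label{mom}
For every set $S$ of edges of $\La_r$,
\[
\EE_\phi\exp\bigl(\bigl|H_S-|S|/2\bigr|/b(r)\bigr)\le C.
\]
If $q>2$, then $\EE(H_S-|S|/2)^2\lesssim b(L)^2$ for every $S\subset E$.
\end{lemma}

\begin{proof}
We may assume that $r$ is large. Let $\theta=1/b(r)$. For
$0\le\theta'\le\theta$, the measure $\phi$ tilted by $e^{\theta'H_S}$ is
dominated by the plane measure in which all edges are tilted by $\theta$.
Integrating the logarithmic derivative gives
\begin{equation}\label{tilt}
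\log\EE_\phi e^{\theta(H_S-|S|/2)}\le\theta|S|\bigl(u(\theta)-\tfrac12\bigr).
\end{equation}
By (F5), $u(\theta)-\frac12\lesssim\theta$ for $q<2$, and
$u(\theta)-\frac12\lesssim\theta\log(1/\theta)$ for $q=2$. For $q>2$, (F3) and
(F5) give $\ell(\theta)\asymp r$ and
$\ell(\theta')\gtrsim(\theta/\theta')^{1/2}r$. Hence
\[
u'(\theta')\lesssim\De(\ell(\theta'))/\theta'
\lesssim(\theta'/\theta)^{1/6}\De(r)/\theta',
\]
so that $u(\theta)-\frac12\lesssim\De(r)$. In all three cases the right side
of \eqref{tilt} is bounded, by \eqref{b}. Negative $\theta$ is symmetric.

For the second statement, cover the edges with $d_e\asymp r$, $r$ dyadic, by
$O(L/r)$ boxes of radius comparable to $r$ whose doubles contain no frozen
edge. The $O(L)$ edges with bounded $d_e$ are estimated trivially. By (F2) and
the first statement,
\[
\|H_S-|S|/2\|_2\lesssim\sum_r(L/r)\,b(r)\lesssim b(L),
\]
because $b(r)/r\asymp r\De(r)$ grows polynomially when $q>2$.
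\end{proof}

The next lemma extends the upper bound of \cite[Theorem 1.6(i)]{DM} from
crossing events to arbitrary functions of the connections through a box.

\begin{lemma}\label{infl}
Let $q\le2$, and consider the random-cluster measure $\PP$ or $\phi$. Let
$R\le d_e$. Suppose that $F$ depends on the edges of $\La_R(e)$ only through
the partition which they induce on $\partial\La_R(e)$. Then
\[
|\Cov(\om_e,F)|\lesssim\De(R)\sup|F|.
\]
\end{lemma}

\begin{proof}
Assume that $|F|\le1$ and that $R$ is large. Let $r\le R$. The conditional
mean of $\om_e$ given the edges outside $\La_r(e)$ takes values in an interval
of length $\De(r)$. Therefore
\begin{equation}\label{basic}
|\Cov(\om_e,X)|\le\De(r)\,\EE|X|
\end{equation}
whenever $X$ does not depend on the edges of $\La_r(e)$.

Choose $n$ with $R/8<2^n\le R/4$. Let $F_j$ be the value of $F$ after all
edges of $\La_{2^j}(e)$ have been closed, and put $F_{-1}=F$. Then
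\[
F=F_n+\sum_{j=0}^n(F_{j-1}-F_j).
\]
If $F_{j-1}\ne F_j$, then closing $\La_{2^j}(e)$ disconnects two vertices of
$\partial\La_R(e)$. So two distinct clusters of
$\La_R(e)\setminus\La_{2^j}(e)$ cross this annulus. By (F2) this has
probability $O(\pi_4(2^j,R/2))$. Apply \eqref{basic} to $F_n$ with $r=2^n$,
and to $F_{j-1}-F_j$ with $r=2^{j-1}$, using the trivial bound for $j=0$.
By (F4),
\[
|\Cov(\om_e,F)|\lesssim\De(R)+\sum_{j=0}^n\De(2^j)\pi_4(2^j,R/2)
\lesssim\De(R).\qedhere
\]
\end{proof}

We deduce a covariance bound which improves near the boundary. For a small
constant $a>0$ put
\[
w_R(e)=\De(d)\,(d/\rho)^a,\qquad d=\min(d_e,R),\quad\rho=\min(\rho_e,R).
\]

\begin{lemma}\label{cov}
Let $q\le2$ and $R=\max(1,|e-f|)$. Under the random-cluster measure $\PP$ or
$\phi$,
\[
0\le\Cov(\om_e,\om_f)\lesssim w_R(e)\,w_R(f).
\]
\end{lemma}

\begin{proof}
Let $o_R(f)$ be the oscillation of the conditional mean of $\om_f$ given the
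edges outside $\La_R(f)$. It decreases in $R$. With $d$ and $\rho$ defined for
$f$, we claim that
\begin{equation}\label{osc}
o_R(f)\lesssim\De(d)(d/\rho)^{2a}.
\end{equation}
Since $o_R(f)\le o_d(f)\le\De(d)$, we may assume that $\rho\ge2d$. Suppose that
the frozen edges of $\La_\rho(f)$ are open; the other case is dual. Let $\mu^0$
and $\mu^1$ be the free and wired measures on $\La_\rho(f)$ with these edges
held open. Then $o_R(f)\le\mu^1(\om_f)-\mu^0(\om_f)$.

Let $O$ be the event that $\La_\rho(f)\setminus\La_d(f)$ contains an open
circuit, frozen edges being allowed. By monotonicity and (F1),
$\mu^0(O^c)\lesssim(d/\rho)^c$. Conditioning on the outermost circuit gives
$\mu^0(\om_f\mid O)\ge\mu^1(\om_f)$. Since $O$ is determined outside
$\La_d(f)$, we also have $\mu^0(\om_f\mid O^c)\ge\mu^1(\om_f)-\De(d)$. This
proves \eqref{osc} with $2a=c$.

We may assume that $R$ is large. Put $r=\min(d_e,R/3)$, and let $F$ be the
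conditional mean of $\om_f$ given the edges of $\La_r(e)$. It depends only on
the partition induced on $\partial\La_r(e)$, and its oscillation is at most
$o_{R/3}(f)$. Lemma \ref{infl}, applied to $F$ minus a constant, gives
\[
\Cov(\om_e,\om_f)=\Cov(\om_e,F)\lesssim\De(r)\,o_{R/3}(f).
\]
Insert \eqref{osc}, and take the geometric mean of this bound and the one with
$e$ and $f$ exchanged. The lower bound is the FKG inequality.
\end{proof}

These estimates have counterparts for spins.

\begin{lemma}\label{ising}
The following hold for the Ising model.
\begin{enumerate}
\item[(i)] Property {\rm(F2)} holds for arbitrary boundary spins.
\item[(ii)] For $e\ne f$, $\Cov(h_e,h_f)=\Cov(\om_e,\om_f)/(4p^2)$, where
$\om$ is the associated random-cluster configuration. For $S\subset\La_r$,
$\EE_\phi(H_S-\EE_\phi H_S)^4\lesssim b(r)^4$.
\item[(iii)] If $F$ depends on the spins in $\La_R(e)$ only through the spins
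on $\partial\La_R(e)$ and the pairing of the interfaces in this box, then
$|\Cov_\phi(h_e,F)|\lesssim\De(R)\sup|F|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $Z(\tau,\eta)$ be the partition function with spins $\tau$ on
$\partial\La_R$ and $\eta$ on $\La_r$. Its logarithm is supermodular. Hence
\[
J(\tau,\eta)=\log\frac{Z(\tau,\eta)Z(-,-)}{Z(\tau,-)Z(-,\eta)}
\]
increases in each argument and lies in $[0,J(+,+)]$. The density of the law of
$\eta$ under $\tau$ with respect to its law under minus boundary spins is
proportional to $e^{J(\tau,\eta)}$. Finally, $e^{-J(+,+)/2}=Z(+,-)/Z(+,+)$ is
the probability that the wired random-cluster model in the annulus has no open
crossing. By (F1), $J(+,+)\lesssim(r/R)^c$.

(ii) Given the spins, the $\om_e$ are independent with means $p(1-2h_e)$. This
gives the identity. The moment bound follows from Lemma \ref{mom} and Jensen's
inequality.

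(iii) Fix arbitrary spins outside $\La_r(e)$. By (i) and the Markov property,
the law in $\La_{r/2}(e)$ has a bounded density $g$ with respect to $\phi$,
which depends only on the spins on $\partial\La_{r/2}(e)$. The conditional mean
of $h_e$ differs from $\EE_\phi h_e$ by
\[
\Cov_\phi(h_e,g)=-\frac1{2p}\Cov_\phi\bigl(\om_e,\EE_\phi[g\mid\om]\bigr).
\]
The function $\EE_\phi[g\mid\om]$ depends only on which vertices of
$\partial\La_{r/2}(e)$ are connected in $\om$. By Lemma \ref{infl} the
difference is $O(\De(r))$. Thus \eqref{basic} holds for $h_e$, up to a
constant.

Now repeat the proof of Lemma \ref{infl}, setting the spins of $\La_{2^j}(e)$
to plus instead of closing edges. This can change the pairing only if at least
four interface arcs join $\partial\La_R(e)$ to $\La_{2^j+1}(e)$. By (F6) the
resulting sum is $\sum_j2^{-j}(2^j/R)^2\lesssim1/R\asymp\De(R)$.
\end{proof}

Part (a) of the theorem rests on the following lemma, which says that for
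$q\le2$ the data of a cell carry almost no information about its energy. For
independent percolation this is the decorrelation of crossings from majority
in \cite{BKS}.

\begin{lemma}\label{cell}
Let $Q$ be a cell of side $s$ in the plane, and put $v(s)=\Var_\phi H_Q$. If
$q\le2$, then in both models
\[
v(s)\asymp b(s)^2,\qquad\EE_\phi V_Q=(1+o(1))\,v(s)\quad(s\to\infty).
\]
If $q>2$, then $\EE_\phi V_Q\gtrsim b(s)^2$ for large $s$.
\end{lemma}

\begin{proof}
Let $q\le2$. The upper bound for $v(s)$ follows from Lemmas \ref{mom} and
\ref{ising}. The lower bound follows from positivity of covariances if $q<2$,
and from (F6) if $q=2$.

Put $U=\EE_\phi[H_Q\mid\Pi_Q]-\EE_\phi H_Q$, so that
$v(s)=\EE_\phi V_Q+\EE_\phi U^2$. With $F=\operatorname{sgn}U$ we have
$\EE_\phi|U|=\Cov_\phi(F,H_Q)$. Fix $\eta>0$, and let $S$ consist of the edges
of $Q$ within distance $2\eta s$ of its boundary. By Lemma \ref{cov},
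$\Var_\phi H_S\lesssim\eta s^2\Gamma(s)$. To each of the other edges we apply
Lemma \ref{infl} or Lemma \ref{ising}(iii) with $R=\eta s$. This gives
\[
\EE_\phi|U|\lesssim\sqrt\eta\,b(s)+s^2\De(\eta s).
\]
For fixed $\eta$ the last term is $o(b(s))$, because $q\le2$. Hence
$\EE_\phi|U|=o(b(s))$. Since $\EE_\phi U^4\lesssim b(s)^4$, H\"older's
inequality yields $\EE_\phi U^2=o(b(s)^2)$.

Let $q>2$. Put $r=s/20$ and centre all boxes at the centre of $Q$. With
probability at least $c$ there is an open circuit in
$\La_{8r}\setminus\La_{4r}$. On this event $\Pi_Q$ does not depend on the
edges of $\La_{4r}$. So it suffices to bound the variance of $H_{\La_{4r}}$
from below under an arbitrary boundary condition on $\La_{4r}$. By FKG this
variance is at least that of $H_{\La_r}$. An open circuit and a dual circuit
in $\La_{4r}\setminus\La_{2r}$ each occur with probability at least $c$. By
\eqref{shift}, the conditional means of $H_{\La_r}$ on these two events differ
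by at least $cr^2\De(r)\asymp b(s)$.
\end{proof}

We can now bound the Fourier transform. From here on $b=b(L)$.

\begin{proposition}\label{decay}
Let $L$ be large and $|t|\le\pi$.
\begin{enumerate}
\item[(i)] Under the assumptions of part {\rm(a)} of the theorem,
\[
\EE\bigl|\EE[e^{itH}\mid\G_s]\bigr|\le e^{-ct^2b^2}+e^{-c\sqrt L}.
\]
\item[(ii)] If $q>2$ and $B$ is $B_1$ or $B_2$, then for every configuration
outside $B$,
\[
\bigl|\EE[e^{itH_B}\mid\text{edges outside }B]\bigr|\le Ce^{-c|t|b}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\ell_0$ be a large fixed power of two, and let $Q$ be a cell of side
$\ell\ge\ell_0$ in the plane. Let $Y$ be the difference of two copies of $H_Q$
which are independent given $\Pi_Q$. Then
\[
1-\EE_\phi|\psi_Q(t)|\ge\tfrac12\EE_\phi\bigl(1-|\psi_Q(t)|^2\bigr)
=\tfrac12\EE(1-\cos tY).
\]
We have $\EE Y^2\gtrsim b(\ell)^2$ by Lemma \ref{cell}, and
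$\EE Y^4\lesssim b(\ell)^4$. Since $1-\cos x\ge x^2/2-x^4/24$,
\begin{equation}\label{one}
1-\EE_\phi|\psi_Q(t)|\ge ct^2b(\ell)^2\qquad\text{for }|t|\le c/b(\ell).
\end{equation}
For $\ell=\ell_0$ this holds for all $|t|\le\pi$, with a smaller constant,
because $Y=1$ has positive probability. To see this, compare the empty
configuration with a single open interior edge. In the Ising model, compare
one interior minus spin with two adjacent ones, all other spins being plus.

Let $\ell_0\le\ell\le\varepsilon L/10$ be a power of two. Choose
$n\asymp(L/\ell)^2$ cells $Q_j$ of side $\ell$ such that the concentric boxes
of radius $2\ell$ are disjoint and lie in $B$. Let $\mathcal H$ be generated
by their data and by the configuration outside them. It contains $\G_s$ for
$s\ge\ell$, as well as all events determined outside $B$. By Lemma \ref{inv},
\[
|\EE[e^{itH}\mid\mathcal H]|=\prod_j|\psi_{Q_j}(t)|.
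\]
By (F2), the conditional mean of $1-|\psi_{Q_j}(t)|$ given everything outside
the $j$th box is at least a constant times its mean under $\phi$. Conditioning
successively, we obtain
\begin{equation}\label{many}
\EE\Bigl[\,|\EE[e^{itH}\mid\mathcal H]|\ \Big|\ \text{outside }B\Bigr]
\le\exp\bigl(-ct^2L^2\Gamma(\ell)\bigr)
\end{equation}
for all $t$ for which \eqref{one} holds.

(i) If $q<2$, take $\ell=\ell_0$. If $q=2$, take $\ell\asymp\sqrt L$ when
$|t|\le c/b(\ell)$; then $\ell\le s$ and $L^2\Gamma(\ell)\asymp b^2$. For
larger $|t|$ take $\ell_0$, and note that $t^2L^2\gtrsim L/\log L$.

(ii) There is nothing to prove when $|t|\le C/b$. If $|t|\ge c/b(\ell_0)$, use
$\ell_0$ and $b\lesssim L^2$. In the remaining range choose $\ell$ maximal
subject to $|t|\le c/b(\ell)$. Then $|t|b(\ell)\asymp1$, and the exponent in
\eqref{many} has size $(L/\ell)^2\gtrsim b/b(\ell)\asymp|t|b$.
\end{proof}

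In part (a) we may assume that $s=o(L)$, since decreasing $s$ enlarges $\G_s$.
Choose $T=T(L)\to\infty$ with $Ts=o(L)$. Call a cell \emph{inner} if it is a
full square at distance at least $Ts$ from the frozen edges. The other cells
contain $o(L^2)$ edges of $E$. Let $n$ be the number of inner cells. Since
$\Gamma(s)\asymp\Gamma(L)$, we have $nv(s)\asymp b^2$.

\begin{lemma}\label{total}
Under the assumptions of part {\rm(a)}, $\Var H\le(1+o(1))\,nv(s)$.
\end{lemma}

\begin{proof}
By (F2), $\Var H_Q\le\EE(H_Q-\EE_\phi H_Q)^2\le(1+o(1))v(s)$ uniformly over
inner cells. We must show that the pairs $(e,f)$ which do not lie in a common
inner cell contribute $o(b^2)$. By Lemma \ref{ising}(ii), Lemma \ref{cov}
applies to $h_e$ in both models. Group the pairs by the dyadic scale
$R\lesssim L$ of their distance. By (F3), $r\De(r)\lesssim r^{-\gamma}$, where
$\gamma=0$ for $q=2$ and $0<\gamma<\min(a,1/2)$ is small for $q<2$.

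First take the pairs with $|e-f|\le3\min(d_e,d_f)$; on the torus these are all
pairs. Their covariances are $O(\De(R)^2)$. Those with an edge outside the
inner cells contribute $o(L^2)\Gamma(L)=o(b^2)$. If $e$ and $f$ lie in
different cells, then $e$ is within distance $O(R)$ of the grid. Such pairs
contribute at most
\[
CL^2\sum_R\min(1,R/s)\,R^{-2\gamma}\lesssim
\begin{cases}L^2s^{-2\gamma},&q<2,\\ L^2(1+\log(L/s)),&q=2.\end{cases}
\]
By the assumptions on $s$ this is $o(b^2)$.

For the remaining pairs both $d_e$ and $d_f$ are $O(R)$. Consider a box of
radius $O(R)$ and dyadic numbers $d\le\rho\le R$. The box contains $O(\rho d)$
edges with $\min(d_e,R)\asymp d$ and $\min(\rho_e,R)\asymp\rho$. Indeed, either
$\rho\asymp R$, or these edges are within $O(\rho)$ of a marked point. The sum
of $w_R$ over the box is therefore at most
\[
C\sum_{\rho\le R}\ \sum_{d\le\rho}\rho\,d^{-\gamma}(d/\rho)^a\lesssim R^{1-\gamma}.
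\]
As $O(L/R)$ boxes suffice, these pairs contribute
$\sum_RO(LR^{1-2\gamma})=O(L^{2-2\gamma})$. This is $o(b^2)$, also for $q=2$.
\end{proof}

For part (b) we need to know that every admissible value of $H$ has a
probability of the expected order.

\begin{lemma}\label{pos}
Let $q>2$. For large $L$ and $|m-\EE H|\le Mb$ we have $\PP(H=m)\ge c(M)/b$.
\end{lemma}

\begin{proof}
Let $\zeta$ be the configuration on $S=E\setminus(B_1\cup B_2)$. With
probability at least $c$, each $B_i$ is surrounded by an open circuit within
its double. In that case at most one cluster of $\zeta$ touches both boxes.
The cluster count then splits into two terms, so the configurations in $B_1$
and $B_2$ are independent given $\zeta$. By Lemma \ref{mom} and Markov's
inequality, with probability at least $c/2$ we have in addition
\[
\bigl|H_S-|S|/2\bigr|\le Cb,\qquad
\EE\bigl[\,\bigl|H_{B_i}-|B_i|/2\bigr|\ \big|\ \zeta\bigr]\le Cb\quad(i=1,2).
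\]
Call such $\zeta$ good.

If the lemma fails, there are $L\to\infty$, admissible $m$ and good $\zeta$
with $b\,\PP(H=m\mid\zeta)\to0$. Along a subsequence the conditional laws of
$(H_{B_i}-|B_i|/2)/b$ converge, and the bounded sequence
$(m-H_S-|B_1|/2-|B_2|/2)/b$ converges to some $x$. By Proposition
\ref{decay}(ii), the limiting characteristic functions are bounded by
$Ce^{-c|\tau|}$. So the limit laws have real analytic densities $f_1,f_2$,
which are positive outside a discrete set. Fourier inversion and dominated
convergence give
\[
b\,\PP(H=m\mid\zeta)\longrightarrow(f_1*f_2)(x)>0,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of the Theorem]
(a) Sums over $Q$ now run over the inner cells. Put $V=\sum_QV_Q$. By (F2) and
Lemma \ref{cell}, $\EE V=(1+o(1))nv(s)$. The fourth moment bounds give
$\EE V_Q^2\lesssim b(s)^4$. Each $V_Q$ is a function of the configuration in
$Q$. Hence, for fixed large $j$, (F2) bounds the covariance of $V_Q$ and
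$V_{Q'}$ by $Cj^{-c}b(s)^4$ when the cells are at distance at least $js$. Thus
\[
\Var V\lesssim(nj^2+n^2j^{-c})\,b(s)^4 .
\]
Letting $L\to\infty$ and then $j\to\infty$, we see that $V/(nv(s))\to1$ in
probability.

Write
\[
H-\EE H=Z+W,\qquad Z=\sum_QZ_Q,\quad Z_Q=H_Q-\EE[H_Q\mid\Pi_Q].
\]
By Lemma \ref{inv}, $Z$ and $W$ are orthogonal and $\EE Z^2=\EE V$. With
$D^2=\Var H$, Lemma \ref{total} therefore yields
\[
D^2=(1+o(1))\,nv(s)\asymp b^2,\qquad\EE W^2=o(b^2).
\]
Given $\G_s$, the $Z_Q$ are independent and centred, with total variance $V$.
Moreover, $\sum_Q\EE Z_Q^4\lesssim nb(s)^4=o(D^4)$. Lyapunov's theorem, applied
conditionally, shows that for every real $\tau$
\[
\EE\Bigl|\EE\bigl[e^{i\tau(H-\EE H)/D}\mid\G_s\bigr]-e^{-\tau^2/2}\Bigr|\longrightarrow0 .
\]
Substitute $t=\tau/D$ in \eqref{fourier}. Proposition \ref{decay}(i) justifies
passage to the limit in the integral, and we get
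\begin{equation}\label{llt}
\EE\sup_{m\in\Z}\Bigl|D\,\PP(H=m\mid\G_s)
-\frac1{\sqrt{2\pi}}\,e^{-(m-\EE H)^2/(2D^2)}\Bigr|\longrightarrow0 .
\end{equation}
By averaging, the same approximation holds for $D\,\PP(H=m)$. For
$|m-\EE H|\le Mb$ the Gaussian term is bounded below. So the density in Lemma
\ref{inv} tends to $1$ in $L^1(\PP)$, uniformly in $m$. This proves (a).

(b) The bound $\PP(A_K)\ge c^{K^2}$ follows from (F1) and FKG. Put
$f(j)=\PP(H=j\mid A_K)$. The event $A_K$ is determined outside $B_1$. Hence
Proposition \ref{decay}(ii) and Fourier inversion give
\begin{equation}\label{lip}
f(j)\le C/b,\qquad|f(j+1)-f(j)|\le C_1/b^2,
\end{equation}
with constants independent of $K$. By Lemma \ref{pos},
\[
\frac{\PP^m(A_K)}{\PP(A_K)}=\frac{f(m)}{\PP(H=m)}\le C(M)\,bf(m).
\]
It remains to show that $bf(m)\lesssim K^{-1/3}$ for $K\ge K_0(M)$, since
smaller $K$ are covered by \eqref{lip}.

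Let $S$ be the union of the boxes $\La_r(x_j)$ from the definition of $A_K$.
Write $H-|E|/2=Y_1+Y_2$ with $Y_1=H_S-|S|/2$. On $A_K$, condition on the $K^2$
outermost circuits and on everything outside them. Their interiors are then
independent. By \eqref{shift}, the conditional mean of $Y_1$ is at least
\[
\mu=cK^2r^2\De(r)\asymp K^2b(r).
\]
By (F2) and Lemma \ref{mom}, its conditional variance is $O(K^2b(r)^2)$.
Chebyshev's inequality gives
\[
\PP(Y_1\le\mu/2\mid A_K)\lesssim K^{-2}.
\]
Since $\iota\ge1/2$, (F3) gives $\mu/b\asymp\De(r)/\De(L)\gtrsim K^{1/3}$. The
event $A_K$ is increasing and $\{Y_2\le-\mu/4\}$ is decreasing. By FKG and
Lemma \ref{mom},
\[
\PP(Y_2\le-\mu/4\mid A_K)\le\PP(Y_2\le-\mu/4)\lesssim K^{-2/3}.
\]
Lemma \ref{mom} also gives $m-|E|/2\le(M+C)b$, which is less than $\mu/4$ for
$K\ge K_0(M)$. Consequently
\[
\PP(H\le m\mid A_K)\lesssim K^{-2/3}.
\]
Put $y=bf(m)$. By \eqref{lip}, $f(m-j)\ge y/(2b)$ for all integers
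$0\le j\le yb/(2C_1)$. Therefore $\PP(H\le m\mid A_K)\ge y^2/(4C_1)$, and
$y\lesssim K^{-1/3}$, as required.
\end{proof}

\end{document}
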